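\documentclass[12pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\so}{\mathfrak{so}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Untwisting foliations of Euclidean space]{Untwisting singular Riemannian foliations of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every singular Riemannian foliation of Euclidean space is obtained from one of a round sphere, by taking the cone and sweeping it along an affine leaf with an Abelian group of screw motions. It follows that such a foliation is homogeneous exactly when its slice foliation at the affine leaf is.
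\end{abstract}

\maketitle

\section{Introduction}

A \emph{singular Riemannian foliation} of a complete Riemannian manifold is a partition into connected, injectively immersed submanifolds, the \emph{leaves}, with two properties. First, a geodesic normal to one leaf is normal to all the leaves it meets. Second, each vector tangent to a leaf extends to a \emph{vertical} field, that is, a smooth vector field tangent to all leaves. The foliation is \emph{regular} if all leaves have the same dimension, and \emph{homogeneous} if they are the orbits of a connected Lie group acting by isometries.

In Euclidean space, the oldest structure results concern isoparametric foliations. By Segre \cite{Segre38} for hypersurfaces and Terng \cite{Terng85} in general, each is the product of a Euclidean factor with the cone over a foliation of a sphere. Gromoll and Walschap \cite{GW97,GW01} showed that the fibers of a Riemannian submersion defined on $\R^n$ are the orbits of an Abelian group of screw motions. Speran\c{c}a and Weil \cite{SW20} closed a gap in the proof, and together with \cite{FGLT15} this classifies the regular foliations. The singular case was taken up by Boltner \cite{Boltner07}. Assuming the leaves to be closed, he proved that one of them is an affine subspace, established homogeneity under additional hypotheses, and constructed inhomogeneous examples with non-compact leaves. To our knowledge, it has remained open how a singular foliation can vary along its affine leaf, and even whether it must be homogeneous when its slice foliation there is homogeneous.

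We answer both questions. There is no hypothesis on the leaves, which in particular need not be closed.

\begin{maintheorem}
\label{MT}
Let $\F$ be a singular Riemannian foliation of $\R^n$. For a suitable choice of origin, there are
\begin{enumerate}[(i)]
\item an orthogonal decomposition $\R^n=E\oplus V$,
\item a singular Riemannian foliation $\F_0$ of $V$ having $\{0\}$ as a leaf,
\item a continuous homomorphism $\rho\colon E\to\SO(V)$ whose image permutes the leaves of $\F_0$,
\end{enumerate}
such that the leaves of $\F$ are the sets
\begin{equation}
\label{E:leaves}
\{(t,\rho(t)v) : t\in E,\ v\in L\},\qquad L\in\F_0 .
\end{equation}
Conversely, for any data (i)--(iii), these sets form a singular Riemannian foliation.
\end{maintheorem}

Here $\F_0$ is the slice foliation at the leaf $E$, and it is the cone over a singular Riemannian foliation of the unit sphere $SV$. Thus Theorem \ref{MT} reduces the classification problem in Euclidean spaces to the one in round spheres. The latter is still open; see \cite{Radeschi14} for many inhomogeneous examples.

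The proof is modelled on Mendes' work on lifting isometries of orbit spaces \cite{Mendes20}. He takes an arbitrary smooth lift of an isometry, conjugates it by homotheties, and obtains a linear isometric lift in the limit. We use this idea twice, rescaling only the factor $V$. Applied to the geodesic flow, it produces a limit flow that moves only in the directions of $E$, and a volume estimate for this flow shows that translations along $E$ permute the leaves. Applied to vertical fields, it then lifts the induced transformations of the leaf space to linear isometries of $V$.

The first consequence is a criterion for homogeneity, which has no analogue in spheres or hyperbolic spaces (Remark \ref{R:curved}).

\begin{maintheorem}
\label{MT:hom}
In Theorem \ref{MT}, $\F$ is homogeneous if and only if $\F_0$ is. In particular, a singular Riemannian foliation of $\R^n$ is homogeneous whenever the dimensions of any two leaves differ by at most three.
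\end{maintheorem}

The classification of regular foliations is the case where the dimensions are all equal. By combining Theorem \ref{MT} with the main theorem of \cite{Mendes20}, we can also list the foliations with a prescribed slice representation:

\begin{maintheorem}
\label{MT:list}
Let $G\subset\SO(V)$ be a compact connected group. The singular Riemannian foliations of $E\oplus V$ which have $E$ as a leaf, and whose leaves meet $V$ in the $G$-orbits, correspond bijectively to the continuous homomorphisms $E\to\Isom(SV/G)$.
\end{maintheorem}

Section \ref{S:lines} collects the facts about horizontal lines that we need. In Section \ref{S:translating} we show that translations along $E$ permute the leaves, and in Section \ref{S:lifting} we complete the proof of Theorem \ref{MT} and discuss its limits. Theorems \ref{MT:hom} and \ref{MT:list} are deduced in Section \ref{S:homogeneous}.

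\section{Horizontal lines}
\label{S:lines}

Throughout, $\F$ is a singular Riemannian foliation of $\R^n$, and $L_x$ is the leaf through $x$. The leaves are the orbits of the group generated by the flows of compactly supported vertical fields. A union of leaves is called \emph{saturated}, and a line normal to the leaves is called \emph{horizontal}.

Let $\ell$ be the largest dimension of a leaf, and $M$ the union of the $\ell$-dimensional leaves. A smooth function $f$ on an open subset of $M$ is \emph{basic} if it is locally constant along the leaves. A vector field $W$ is \emph{foliate} if $Wf$ is basic for every basic $f$. We take the following standard facts from \cite[Chapter 6]{Molino88} and \cite{LT10}, and part (c) from the equifocality theorem of \cite{AT08}.

\begin{lemma}
\label{L:standard}
\leavevmode
\begin{enumerate}[(a)]
\item The distance to a saturated set is constant on each leaf. In particular, $d(x,L_y)=d(y,L_x)$ for all $x,y$.
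\item The set $M$ is open and dense, and on it $\F$ is locally given by Riemannian submersions. Its complement is a countable union of submanifolds $\Sigma$ of codimension at least two. Each $\Sigma$ is foliated by leaves of one dimension $\ell_\Sigma$, and $\dim\Sigma-\ell_\Sigma<n-\ell$.
\item Let $f$ be basic near $x\in M$. Then $x$ has a connected neighborhood $P$ in $L_x$ such that, for every $s\in\R$, the map $y\mapsto y+s\nabla f(y)$ is a submersion from $P$ to a single leaf.
\end{enumerate}
\end{lemma}

By (b), the gradient of a basic function is foliate, and every normal vector at a point of $M$ is a value of such a gradient. The differential of the map in (c) is $u\mapsto u+sHu$, where $H$ is the Hessian of $f$. So a horizontal line that meets $M$ has only finitely many points outside $M$.

Identify $T^*\R^n$ with $\R^n\times\R^n$, and put
\[ N=\{(x,\zeta):\zeta\perp T_xL_x\},\qquad N_M=\{(x,\zeta)\in N: x\in M\}. \]
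The set $N$ is closed, being the annihilator of the vertical fields. The set $N_M$ is a manifold of dimension $2n-\ell$, and by (b), $N\setminus N_M$ is a countable union of manifolds of smaller dimension.

\begin{lemma}
\label{L:flow}
If a complete vector field on $\R^n$ is foliate on $M$, then its flow permutes the leaves of $\F$.
\end{lemma}

\begin{proof}
We first check that $N_M$ is dense in $N$. Flows of vertical fields identify a neighborhood of any point $x$ with the product of a ball in $T_xL_x$ and a ball in $x+(T_xL_x)^\perp$, the first factor running along leaves. Since $M$ is dense and saturated, the normal vectors $\zeta$ at $x$ with $x+\zeta\in M$ are dense near $0$. For such $\zeta$ we have $(x+s\zeta,\zeta)\in N_M$ for all but finitely many $s$, so $(x,\zeta)\in\overline{N_M}$. As $\overline{N_M}$ is closed and invariant under scaling of $\zeta$, it equals $N$.

Let $\psi_s$ be the flow, and fix $s$. The points whose trajectory leaves $M$ between times $0$ and $s$ form a null set, because the submanifolds $\Sigma$ have codimension at least two. At all other points, $d\psi_s$ maps the tangent space of the leaf onto the tangent space of a leaf. By density, the cotangent lift of $\psi_s$ maps $N$ into $N$, and so does that of $\psi_{-s}$. Hence $\psi_s$ permutes the vertical fields, and therefore the leaves.
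\end{proof}

The next lemma says that the mean curvature of the leaves is basic. This is known, compare \cite{GW97,AR15}; we include a proof that makes no assumption on the leaves.

\begin{lemma}
\label{L:laplace}
If $f$ is basic, then so is $\Delta f$.
\end{lemma}

\begin{proof}
Let $P$ be as in Lemma \ref{L:standard}(c), and small. For $x\in P$, let $H_x$ be the Hessian of $f$, let $u_1,\dots,u_\ell$ be an orthonormal basis of $T_xL_x$, and consider the polynomials
\[ d_x(s)=\det(1+sH_x),\qquad p_x(s)=\Big|\bigwedge_{i=1}^\ell(u_i+sH_xu_i)\Big|^2 .\]
For small $s$, the map $y\mapsto y+s\nabla f(y)$ covers a map of the base of a local Riemannian submersion defining $\F$. The squared Jacobian of the latter map is $d_x(s)^2/p_x(s)$, so this rational function does not depend on $x\in P$.

Since $H_x$ is symmetric, $d_x$ has only real roots. So the non-real roots of $p_x$ are the non-real poles of a function independent of $x$. By Lemma \ref{L:standard}(c), the real roots of $p_x$ do not depend on $x$ either. As $p_x(0)=1$ and $\deg p_x\leq 2\ell$, only finitely many polynomials $p_x$ are possible, and by continuity $p_x$ is independent of $x\in P$. The same then holds for $d_x$, and for $\Delta f(x)=d_x'(0)$.
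\end{proof}

Our last tool is the soul construction of Cheeger and Gromoll \cite{CG72}, which was applied to foliations of $\R^n$ in \cite{GW97,Boltner07}.

\begin{lemma}
\label{L:soul}
There is a saturated affine subspace $E\subset\R^n$ such that, for each leaf $L$, the function $d(\cdot,L)$ is bounded on $E$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:standard}(a), which we use repeatedly, it suffices to treat one leaf $L$. Call a unit speed half-line $\gamma$ a \emph{ray} if $d(\gamma(s),L)=s$ for all $s\geq0$. For $s>0$, let $R_s$ be the set of points $\gamma(s)$, where $\gamma$ is a ray.

The set $R_s$ is saturated. Indeed, let $x\in L_{\gamma(s)}$, and choose $y\in\overline L$ with $|x-y|=s$. For each $s'>s$ there is $x'\in\overline{L_{\gamma(s')}}$ with $|x'-x|\leq s'-s$. Since $d(x',L)=s'$, the point $x'$ lies on the half-line from $y$ through $x$, at distance $s'$ from $y$. So this half-line is a ray.

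It follows that $C=\{x: d(x,R_s)\geq s\text{ for all }s>0\}$ is closed and saturated, and it contains $L$. It is convex, because its complement is a union of open half-spaces, one for each ray. Suppose $d(\cdot,L)$ were unbounded on $C$, and fix $y\in L$. There would be points $x_j\in C$ with $|x_j-y|=d(x_j,L)\to\infty$. The segments $[y,x_j]$ would subconverge to a ray contained in $C$, which is absurd. So all leaves in $C$ meet one fixed ball.

Let $E\subset C$ be a non-empty, closed, convex, saturated set of least dimension. Its relative boundary $\partial E$ is saturated, because flows of vertical fields restrict to homeomorphisms of $E$. If $\partial E\neq\emptyset$, then $d(\cdot,\partial E)$ is concave on $E$ and constant on leaves, and it attains a maximum. The set of maxima is closed, convex, saturated, and of smaller dimension, a contradiction. So $\partial E=\emptyset$, and $E$ is an affine subspace.
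\end{proof}

\section{Translating leaves}
\label{S:translating}

This section contains the main step in the proof of Theorem \ref{MT}.

\begin{proposition}
\label{P:translate}
Let $E$ be any affine subspace with the properties in Lemma \ref{L:soul}. Then the translations parallel to $E$ permute the leaves of $\F$, and $E$ is a leaf.
\end{proposition}

Place the origin in $E$, and let $k=\dim E$ and $V=E^\perp$. Write points as $x=(t,v)$ and covectors as $\zeta=(\xi,\eta)$ according to $\R^n=E\oplus V$, and likewise split $\nabla=\nabla_E+\nabla_V$ and $\Delta=\Delta_E+\Delta_V$.

The function $|v|^2=d(x,E)^2$ is constant on leaves. Applying Lemma \ref{L:flow} to its gradient, we see that the maps
\[ h_\lambda(t,v)=(t,\lambda v),\qquad\lambda>0, \]
permute the leaves; this is a global form of Molino's homothetic transformation lemma \cite{Molino88}. Thus $\F$ is a singular Riemannian foliation for each of the Euclidean metrics $dt^2+\lambda^2dv^2$. Consequently, if $f$ and $f'$ are basic, then so are
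\[ \langle\nabla_Ef,\nabla_Ef'\rangle+\lambda^{-2}\langle\nabla_Vf,\nabla_Vf'\rangle \quad\text{and}\quad \Delta_Ef+\lambda^{-2}\Delta_Vf,\]
the second by Lemma \ref{L:laplace}. Since $\lambda$ is arbitrary,
\begin{equation}
\label{E:basic}
\langle\nabla_Ef,\nabla_Ef'\rangle,\quad |\nabla_Vf|^2,\quad\text{and}\quad\Delta_Ef\quad\text{are basic.}
\end{equation}
Moreover, $N$ is preserved by the geodesic flow of each of these metrics, which is $(t,v,\zeta)\mapsto(t+s\xi,v+s\lambda^{-2}\eta,\zeta)$. Letting $\lambda\to\infty$, we find that $N$ is preserved by the Hamiltonian flow
\[ \phi_s(t,v,\zeta)=(t+s\xi,v,\zeta). \]

Given $(x,\zeta)\in N_M$, choose a basic function $f$ with $\nabla f(x)=\zeta$, and let $H$ be its Hessian at $x$. Define
\[ D\colon T_xL_x\to E,\qquad Du=\partial_u(\nabla_Ef), \]
so that $Du$ is the $E$-component of $Hu$. Near $x$, the restriction of $\nabla f$ to the leaf is determined linearly by $\zeta$. So $D$ depends only on $(x,\zeta)$, and is linear in $\zeta$. Our aim is to prove that $D=0$.

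\begin{lemma}
\label{L:nilpotent}
The map $D$ takes values in $Z_x:=T_xL_x\cap E$, and it is a nilpotent endomorphism of $T_xL_x$.
\end{lemma}

\begin{proof}
As in the regular case \cite{GW01}, we exploit the fact that the volume element of a leaf evolves polynomially. For an orthonormal basis $u_1,\dots,u_\ell$ of $T_xL_x$, put
\[ \Lambda(s)=\bigwedge_{i=1}^\ell(u_i+sDu_i),\qquad
\kappa_x(\zeta)=\langle\Lambda'(0),\Lambda(0)\rangle=\sum_{i=1}^\ell\langle Du_i,u_i\rangle .\]

\emph{Step 1: the norm of the linear form $\kappa_x$ is constant along each leaf in $M$.} By \eqref{E:basic}, the field $W=\nabla_Ef$ is foliate, so it projects to a field $\overline W$ on the base of a local submersion. If the $e_\alpha$ are the horizontal lifts of an orthonormal frame of the base, then
\[ \sum_\alpha\langle\partial_{e_\alpha}W,e_\alpha\rangle=\sum_\alpha\langle[e_\alpha,W],e_\alpha\rangle=\operatorname{div}\overline W .\]
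Hence $\kappa(\nabla f)=\Delta_Ef-\operatorname{div}\overline W$, which is basic by \eqref{E:basic}. As this holds for all basic $f$, the claim follows.

\emph{Step 2: $|\Lambda(s)|$ is the Jacobian of $\phi_s$.} Let $m$ be the measure on $N_M$ given by Lebesgue measure on $M$ and on the normal spaces. A local Riemannian submersion $U\to Q$ defining $\F$ induces a submersion $N_M|_U\to T^*Q$. Under it, the symplectic form of $T^*Q$ pulls back to the restriction $\omega$ of the symplectic form of $T^*\R^n$ (compare \cite{LT10}). So
\[ \ker\omega=\{(u,Hu):u\in T_xL_x\}, \]
and $m$ is the product of the volume on $\ker\omega\cong T_xL_x$ and the symplectic volume on $TN_M/\ker\omega$.

For each $s$, the open set $N_M\cap\phi_{-s}(N_M)$ has full measure in $N_M$, because $N\setminus N_M$ has smaller dimension. On this set $\phi_s$ is an open embedding into $N_M$ that preserves $\omega$, and $d\phi_s(u,Hu)=(u+sDu,Hu)$. Its Jacobian with respect to $m$ is therefore $|\Lambda(s)|$.

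\emph{Step 3: $\kappa=0$.} Fix $x_0=(t_0,v_0)\in M$, and let
\[ B_R=\{(t,v,\zeta)\in N_M: |t|\leq R,\ |v|\leq|v_0|+1,\ |\zeta|\leq1\}. \]
Below, the $c_i$ are positive constants independent of $R$. For $|s|\leq R$, the map $\phi_s$ sends almost all of $B_R$ into $B_{2R}$, so by Step 2,
\[ \int_{B_R}|\Lambda(s)|\,dm\leq m(B_{2R})= c_1R^k. \]
All norms on the space of $\bigwedge^\ell\R^n$-valued polynomials of degree at most $\ell$ are equivalent. Applied to $s\mapsto\Lambda(Rs)$, this gives
\[ R\,|\kappa_x(\zeta)|\leq R\,|\Lambda'(0)|\leq\frac{c_2}{R}\int_{-R}^R|\Lambda(s)|\,ds .\]
Integrating over $B_R$, we obtain
\begin{equation}
\label{E:growth}
\int_{B_R}|\kappa_x(\zeta)|\,dm\leq c_3R^{k-1}.
\end{equation}

Suppose $\kappa_{x_0}\neq0$. Then $|\kappa_x|\geq\delta>0$ on a ball in $M$ of some radius $\epsilon<1$ around $x_0$. By Step 1 and Lemma \ref{L:standard}(a), the $\epsilon$-neighborhood of the whole leaf $L_{x_0}$ lies in $M$, and the same bound holds on it. This neighborhood is contained in $\{|v|\leq|v_0|+1\}$. Since $d(\cdot,L_{x_0})$ is bounded on $E$, for large $R$ its part with $|t|\leq R$ contains at least $c_4R^k$ disjoint balls of radius $\epsilon$. So the integral in \eqref{E:growth} is at least $c_5R^k$, a contradiction.

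\emph{Step 4: conclusion.} By Steps 2 and 3, the vector field generating $\phi_s$ on $N_M$ has zero divergence with respect to $m$. So $|\Lambda(s)|=1$ for small $s$, and the polynomial $\Lambda$ is constant. This means that $1+sD$ maps $T_xL_x$ onto itself with determinant one, for every $s$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:translate}]
For $z,z'\in Z_x$ we have $\langle Dz,z'\rangle=\langle Hz,z'\rangle$. So the restriction of $D$ to $Z_x$ is symmetric, and by Lemma \ref{L:nilpotent} it is nilpotent. Therefore
\begin{equation}
\label{E:DZ}
\partial_z(\nabla_Ef)=0\qquad\text{for all }z\in Z_x\text{ and all basic }f.
\end{equation}

We next show that $Hz=0$ for $z\in Z_x$, when $x$ lies in the open dense subset of $M$ on which $\dim Z$ is locally constant. Let $F=(f_1,\dots,f_{n-\ell})$ be a submersion defining $\F$ near $x$. For $y$ near $x$, the restriction of $F$ to $y+E$ has constant rank, and its level sets have tangent spaces
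\[ Z=E\cap\{\nabla_Ef_1,\dots,\nabla_Ef_{n-\ell}\}^\perp. \]
By \eqref{E:DZ} these tangent spaces are locally constant along each level set. So the components of the level sets are open pieces of affine subspaces, and both $f$ and $\nabla_Ef$ are constant on them.

Extend $z\in Z_x$ to a smooth local section $\tilde z$ of $Z$. Then $f(y+s\tilde z(y))=f(y)$ for $y$ near $x$ and small $s$. Differentiate at $y=x$ in a direction $w\in V$. Since $\partial_w\tilde z\in E$, the result is
\[ \langle\nabla_Vf(x+sz),w\rangle=\langle\nabla_Vf(x),w\rangle-s\langle\nabla_Ef(x),\partial_w\tilde z\rangle .\]
Thus $\nabla_Vf(x+sz)$ is an affine function of $s$. Its norm is constant by \eqref{E:basic}, so it is constant. Together with \eqref{E:DZ}, this gives $Hz=0$.

Now let $u\in T_xL_x$. Since $Du\in Z_x$,
\[ |Du|^2=\langle Hu,Du\rangle=\langle u,HDu\rangle=0 .\]
By continuity, $D=0$ on all of $N_M$. This says that the constant vector fields with values in $E$ are foliate on $M$. By Lemma \ref{L:flow}, the translations along $E$ permute the leaves.

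In particular, the leaves contained in $E$ have the same tangent space at every point, so they are parallel affine subspaces. The distance to one of them is bounded on $E$, so $E$ is a single leaf.
\end{proof}

\section{Lifting translations}
\label{S:lifting}

We now know that $E$ acts on the set of leaves, and it remains to realize this action by linear isometries of $V$. This is done by the limit argument in the proof of \cite[Theorem A]{Mendes20}, with vertical fields supplying the smooth lifts. The linearization of vertical fields is also the basic tool in \cite{MR19}.

\begin{proof}[Proof of Theorem \ref{MT}]
Choose $E$ by Lemma \ref{L:soul}, and keep the notation of Section \ref{S:translating}. Let $a\in E$. Since $E$ is a leaf, there is a vertical field $U=(U^E,U^V)$ with $U(0,0)=(a,0)$. The maps $h_\lambda$ permute the leaves, so the vector
\[ dh_\lambda^{-1}\big(U(0,\lambda v)\big)=\big(U^E(0,\lambda v),\ \lambda^{-1}U^V(0,\lambda v)\big) \]
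is tangent to the leaf at $(0,v)$. As $\lambda\to0$ it converges to $(a,Bv)$, where $B$ is the differential of $U^V(0,\cdot)$ at $0$. By Proposition \ref{P:translate}, $(a,Bv)$ is then tangent to the leaf at $(t,v)$ for every $t$. Since $|v|$ is constant on leaves, $B$ is skew-symmetric.

Let $\mathfrak h\subset E\oplus\so(V)$ be the set of pairs $(a,B)$ for which the Killing field $(t,v)\mapsto(a,Bv)$ is vertical. It is a subalgebra, with $E$ regarded as Abelian, and we have just shown that it projects onto $E$. It carries an invariant inner product, so it is the sum of its center and $[\mathfrak h,\mathfrak h]$. The latter projects to zero, so the center projects onto $E$. Hence there is a linear map $a\mapsto B_a\in\so(V)$, with commuting values, such that $(a,B_a)\in\mathfrak h$. Put $\rho(a)=\exp B_a$.

The screw motions $(t,v)\mapsto(t+a,\rho(a)v)$ preserve each leaf. So each leaf is transverse to $V$, meets it in a connected submanifold $L$, and has the form \eqref{E:leaves}. Let $\F_0$ be the partition of $V$ into these submanifolds. Following a screw motion with the translation by $-a$ shows that $\rho(a)$ permutes the leaves of $\F_0$. Their tangent spaces are spanned by the smooth fields $v\mapsto U^V(0,v)-B_{U^E(0,v)}v$, with $U$ vertical.

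It remains to compare the condition on geodesics for $\F$ and $\F_0$. Since $\rho(t)$ permutes the leaves of $\F_0$, the tangent space of the leaf \eqref{E:leaves} through a point $(t,v)$ is
\begin{equation}
\label{E:tangent}
\{(a,B_av+w): a\in E,\ w\in T_v\F_0\}.
\end{equation}
So $(\xi,\eta)$ is normal to it if and only if
\[ \eta\perp T_v\F_0\qquad\text{and}\qquad\langle\xi,a\rangle=-\langle\eta,B_av\rangle\quad\text{for all }a\in E. \]
The second condition determines $\xi$ from $\eta$. It is unchanged when $v$ is replaced by $v+s\eta$, because $B_a$ is skew-symmetric. Thus normal lines remain normal for $\F$ if and only if they do for $\F_0$, and $\F_0$ is a singular Riemannian foliation.

This also proves the converse. Given data (i)--(iii), the sets \eqref{E:leaves} are the images of the sets $E\times L$ under a diffeomorphism, so there are enough vertical fields, and the last paragraph applies with $B_a=d\rho(a)$.
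\end{proof}

We record some limits of these results.

\begin{remark}
\label{R:curved}
A regular foliation has trivial, hence homogeneous, slice foliations. Nevertheless it can be inhomogeneous in either of the other two space forms. The Hopf fibration $S^{15}\to S^8$ is an example. For another, take a complete curve in the hyperbolic plane with small non-constant geodesic curvature, together with its parallel curves.
\end{remark}

\begin{remark}
Theorem \ref{MT} has no local version, since the hypersurfaces parallel to an arbitrary one foliate an open subset of $\R^n$. Completeness enters through Lemmas \ref{L:laplace} and \ref{L:soul}, and through the estimate \eqref{E:growth}. We have also used smooth vertical fields throughout, and make no claim about the transnormal submetries of \cite{LW24}, whose definition does not require them.
\end{remark}

\section{Recognizing homogeneous foliations}
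\label{S:homogeneous}

With the normal form of Theorem \ref{MT} in hand, questions about $\F$ become questions about $\F_0$ and its symmetries.

\begin{proof}[Proof of Theorem \ref{MT:hom}]
Suppose $\F_0$ is homogeneous. As $\{0\}$ is a leaf, its tangent spaces are spanned by linear Killing fields. By \eqref{E:tangent} these belong to $\mathfrak h$, and $\mathfrak h$ spans the tangent space of every leaf of $\F$. So the leaves are the orbits of the connected group with Lie algebra $\mathfrak h$.

Conversely, suppose the tangent spaces of $\F$ are spanned by vertical Killing fields. Such a field is tangent to $E$, so it has the form $(At+a,Bv)$ with $A$ and $B$ skew-symmetric. If it is tangent to $V$ at one point of $V$, then $a=0$, and it is tangent to $V$ everywhere. So the tangent spaces of $\F_0$ are spanned by vertical Killing fields of $V$, and $\F_0$ is homogeneous.

Finally, the leaf \eqref{E:leaves} has dimension $\dim E+\dim L$. If the dimensions of the leaves differ by at most three, then $\dim L\leq3$ for all $L\in\F_0$. By \cite{Radeschi12}, a singular Riemannian foliation of a round sphere with leaves of dimension at most three is homogeneous. Hence so is its cone $\F_0$.
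\end{proof}

For Theorem \ref{MT:list} we need \cite[Theorem A]{Mendes20}: for an orthogonal representation $V$ of a compact group $G$, each isometry in the identity component of $\Isom(V/G)$ is induced by a $G$-equivariant isometry of $V$. In particular, the centralizer $K$ of $G$ in $\OO(V)$ maps onto an open subgroup of $\Isom(SV/G)$.

\begin{proof}[Proof of Theorem \ref{MT:list}]
Let $\F$ be a foliation as in the statement. The leaf $E$ has the properties in Lemma \ref{L:soul}, so the proof of Theorem \ref{MT} applies with this $E$. The resulting $\rho$ permutes the $G$-orbits, and so it induces a continuous homomorphism $\tau\colon E\to\Isom(SV/G)$. Extending $\tau(t)$ radially to $V/G$, the leaves of $\F$ are the fibers of the map
\[ E\oplus V\to V/G,\qquad (t,v)\mapsto\tau(-t)(Gv). \]
Thus $\F$ and $\tau$ determine each other.

Now let $\tau$ be any continuous homomorphism. The map from the Lie algebra of $K$ to that of $\Isom(SV/G)$ is onto, and it has a homomorphic section because $K$ is compact. So $\tau$ lifts to a homomorphism $\rho\colon E\to K$, and the converse part of Theorem \ref{MT} produces a foliation that induces $\tau$.
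\end{proof}

\begin{example}
Let $\F_0$ be the cone over the Hopf fibration of $S^{15}$, whose leaves are permuted by $\Spin(9)$. Let $\rho$ map $E=\R^4$ onto a maximal torus of $\Spin(9)$. We obtain a foliation of $\R^{20}$ with one affine leaf of dimension $4$, all other leaves being diffeomorphic to $\R^4\times S^7$. It is inhomogeneous by Theorem \ref{MT:hom}.
\end{example}

Theorem \ref{MT:list} becomes especially simple when $G$ acts irreducibly on $V$. By \cite[Theorem C]{Mendes20}, the identity component of $\Isom(SV/G)$ then has rank at most one. So $\tau$ is trivial on a subspace $E'\subset E$ of codimension at most one, and $E'$ splits off as a common factor of all the leaves. If $V$ is moreover of real type, then $K=\{\pm1\}$ and $\tau$ is trivial. In that case the only foliation with this slice representation is the product one, with leaves $E\times Gv$.

\begin{thebibliography}{99}

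\bibitem{AR15} M.~M. Alexandrino and M. Radeschi, \emph{Isometries between leaf spaces}, Geom. Dedicata \textbf{174} (2015), 193--201.

\bibitem{AT08} M.~M. Alexandrino and D. T\"oben, \emph{Equifocality of a singular Riemannian foliation}, Proc. Amer. Math. Soc. \textbf{136} (2008), 3271--3280.

\bibitem{Boltner07} C. Boltner, \emph{On the structure of equidistant foliations of Euclidean space}, Ph.D. thesis, Universit\"at Augsburg, 2007.

\bibitem{CG72} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. (2) \textbf{96} (1972), 413--443.

\bibitem{FGLT15} L. Florit, O. Goertsches, A. Lytchak, and D. T\"oben, \emph{Riemannian foliations on contractible manifolds}, M\"unster J. Math. \textbf{8} (2015), 1--16.

\bibitem{GW97} D. Gromoll and G. Walschap, \emph{Metric fibrations in Euclidean space}, Asian J. Math. \textbf{1} (1997), 716--728.

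\bibitem{GW01} D. Gromoll and G. Walschap, \emph{The metric fibrations of Euclidean space}, J. Differential Geom. \textbf{57} (2001), 233--238.

\bibitem{LT10} A. Lytchak and G. Thorbergsson, \emph{Curvature explosion in quotients and applications}, J. Differential Geom. \textbf{85} (2010), 117--139.

\bibitem{LW24} A. Lytchak and B. Wilking, \emph{Smoothness of submetries}, arXiv:2411.15324.

\bibitem{Mendes20} R.~A.~E. Mendes, \emph{Lifting isometries of orbit spaces}, arXiv:2004.00097.

\bibitem{MR19} R.~A.~E. Mendes and M. Radeschi, \emph{A slice theorem for singular Riemannian foliations, with applications}, Trans. Amer. Math. Soc. \textbf{371} (2019), 4931--4949.

\bibitem{Molino88} P. Molino, \emph{Riemannian foliations}, Progress in Mathematics, vol.~73, Birkh\"auser, Boston, 1988.

\bibitem{Radeschi12} M. Radeschi, \emph{Low dimensional singular Riemannian foliations in spheres}, Ph.D. thesis, University of Pennsylvania, 2012.

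\bibitem{Radeschi14} M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

\bibitem{Segre38} B. Segre, \emph{Famiglie di ipersuperficie isoparametriche negli spazi euclidei ad un qualunque numero di dimensioni}, Atti Accad. Naz. Lincei Rend. (6) \textbf{27} (1938), 203--207.

\bibitem{SW20} L.~D. Speran\c{c}a and S. Weil, \emph{The metric foliations on Euclidean spaces}, Math. Z. \textbf{295} (2020), 1295--1299.

\bibitem{Terng85} C.-L. Terng, \emph{Isoparametric submanifolds and their Coxeter groups}, J. Differential Geom. \textbf{21} (1985), 79--107.

\end{thebibliography}

\end{document}
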